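\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\goh}{\mathfrak{h}}
\newcommand{\tot}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Kronecker Coefficients and Quantum Marginals in Large Rank]{Large-Rank Asymptotics of Kronecker Coefficients and Quantum Marginal Problems}
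\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
This paper determines the large-rank behavior of the quantum marginal problems for distinguishable particles, bosons and fermions, and of the associated restriction multiplicities, which include Kronecker and plethysm coefficients. Let $N$ be the dimension of the composite system. For highest weights with entries of order $N$, we show that throughout the interior of the weight polytope every multiplicity is positive, and that its logarithm equals the minimum of an explicit convex function up to an error $o(N^2)$. We also show that away from a thin boundary layer, the compatible marginal spectra are cut out by majorization inequalities alone. As applications, we prove full large-deviations principles for random quantum marginals and for Kronecker and plethysm coefficients, with rate functions given by spherical integrals.
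\end{abstract}

\tableofcontents

\section{Introduction}

The action of $\U(a)\times\U(b)$ on $\C^a\otimes\C^b$ gives rise to three much-studied problems. Put $N=ab$, fix a non-increasing vector $\lambda\in\R^N$, and let $\cO_\lambda$ be the set of Hermitian operators on $\C^a\otimes\C^b$ with spectrum $\lambda$.

\begin{itemize}
\item \textbf{The quantum marginal problem \cite{Kly}:} Which pairs $(\mu,\nu)$ occur as the spectra of the two partial traces of an element of $\cO_\lambda$?
\item \textbf{The randomized quantum marginal problem \cite{CDKW, CM}:} How is $(\mu,\nu)$ distributed when this element is chosen uniformly?
\item \textbf{The Kronecker problem:} When $\lambda,\mu,\nu$ are partitions, is the Kronecker coefficient $g(\lambda,\mu,\nu)$ positive, and how large is it?
\end{itemize}

Collins and McSwiggen \cite{CM} derived integral formulae for the densities in the second problem and related them to the third. They proposed the limit of large rank as the main direction for further work, and asked in particular for large-deviations principles for quantum marginals and for Kronecker coefficients \cite[\S5.1]{CM}.

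Here we answer that question, and we obtain asymptotics for each individual coefficient. Let $a,b\to\infty$ with bounded ratio. Let $\lambda$ have at most $N$ parts, of size $O(N)$ and not nearly all equal. If $(\mu,\nu)$ stays away from the boundary of the Newton polytope of $s_\lambda(x_iy_j)$, we prove that
\begin{equation}\label{eqn:intro}
g(\lambda,\mu,\nu)=e^{-o(N^2)}\inf_{x\in\R_{>0}^a,\ y\in\R_{>0}^b}\frac{s_\lambda(x_iy_j)}{x^\mu y^\nu}.
\end{equation}
Here $s_\lambda(x_iy_j)$ is the Schur polynomial evaluated at the $N$ products $x_iy_j$. Outside this polytope the coefficient is zero, so (\ref{eqn:intro}) also locates the threshold for positivity. We need no small parameter and no separation between the parts, and all three partitions may be rectangles. The same theorem covers any fixed number of distinguishable particles, bosons or fermions. For the latter two it gives the asymptotics of plethysm coefficients.

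The upper bound in (\ref{eqn:intro}) is immediate. The lower bound is delicate because character formulae express $g(\lambda,\mu,\nu)$ as a sum with exponentially large cancellations. We instead write it as the integral of a nonnegative function over coherent states. After a small random rotation, a suitable coherent state has an overlap with the highest weight vectors that can be computed by a local limit theorem on the group. Since unitary rotations preserve traces, this rotation does not change the count.

\subsection{Quantum marginal problems and multiplicities}
In fixed dimension, the compatible spectra were described by Klyachko \cite{Kly}, and for fermions by Altunbulak and Klyachko \cite{AK}, through lists of inequalities indexed by nonzero Schubert coefficients. The spectral distributions are computed in \cite{CDKW, CM, Zhang} and their moments in \cite{MM}. Heckman's theorem \cite{Heck} describes the multiplicities when the rank is fixed and the weights grow. In large dimension, Reuvers \cite{Reuvers} showed for pure fermionic states that the Pauli principle accounts for most of the volume of the moment polytope.

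For large rank, the closest work is that of Belinschi, Guionnet and Huang \cite{BGH}. By tilting with spherical integrals, they proved large-deviations principles for Schur's problem and Kostka numbers, with upper bounds and partial lower bounds for Horn's problem and Littlewood--Richardson coefficients. We use their tilting method in Section \ref{sec:ldp}. Narayanan and Sheffield \cite{NS} treated Horn's problem using hives, for which no analogue is known here.

For Kronecker coefficients, Pak and Panova \cite{PP} obtained upper bounds of capacity type from contingency tables. Positivity is NP-hard to decide \cite{IMW}, and it is known for many triples that contain two equal rectangles and a partition with a long first row \cite{IP}. Recently Slonim \cite{Slonim} proved $g\sim f^\lambda f^\mu f^\nu/m!$ for partitions of $m$ of nearly maximal dimension, and found the asymptotics for triples of staircases and of squares. In those cases all rows and columns have length $O(\sqrt m)$. In our regime $\mu$ and $\nu$ have rows of length about $m^{3/4}$.

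Several of our tools have precedents. Franks and Walter \cite{FW} used a local limit theorem to relate the invariant part of a high tensor power of a fixed vector to the Kempf--Ness function \cite{KN}. We need such a result when the dimension of the group is as large as the number of tensor factors. The cubic term then survives in the limit, as in the count of contingency tables by Barvinok and Hartigan \cite{BH}. The ideas of creating expansion by a random perturbation, and of using expansion to find a nearby balanced point, come from work on operator scaling \cite{KLLR, KLR}.

\subsection{Organization of the paper}
In Section \ref{sec:growth} we state the theorems on multiplicities and on compatible spectra, specialize them, and collect some elementary estimates. Section \ref{sec:llt} contains the local limit theorem, and Section \ref{sec:proofs} completes the proofs. In Section \ref{sec:ldp} we pass to the limit and prove the large-deviations principles. Section \ref{sec:further} lists the cases that remain open.

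\section{Growth of the restriction multiplicities}\label{sec:growth}

\subsection{The general setting}
Fix positive integers $k_1,\dots,k_r$ with $k=\sum k_i\ge2$, and fix for each $i$ one of the two choices $W_i=\mathrm{Sym}^{k_i}\C^{n_i}$ or $W_i=\wedge^{k_i}\C^{n_i}$. Put
$$V=W_1\otimes\cdots\otimes W_r,\qquad N=\dim V,\qquad H=\U(n_1)\times\cdots\times\U(n_r),$$
and $n=\max n_i$. We write $\sigma$ for the representation of $H$ on $V$ and for its differential. We give $V$ its orthonormal basis of occupation number states, and we identify vectors in $\R^N$ with diagonal matrices.

Let $\goh$ be the space of tuples $X=(X_1,\dots,X_r)$ of Hermitian matrices of sizes $n_i$, with the pairing $\langle X,X'\rangle=\sum\Tr X_iX_i'$. Let $\tot\subset\goh$ be the diagonal tuples. Let $\goh_0$ and $\tot_0$ be the subspaces in which each component is traceless. The {\it marginals} $\phi(M)\in\goh$ of a Hermitian operator $M$ on $V$ are defined by
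$$\langle X,\phi(M)\rangle=\Tr(\sigma(X)M),\qquad X\in\goh.$$
The map $\psi:\goh\to\tot$ lists the eigenvalues of each component in non-increasing order. We call the elements of its image {\it dominant}.

For non-increasing $\lambda\in\R^N$ with mean $\bar\lambda$, let $\cP_\lambda$ be the convex hull of the permutations of $\lambda$, and put
$$\cA_\lambda=\phi(\cP_\lambda),\qquad \mu^\circ=\bar\lambda\,\phi(\one),\qquad \cA_\lambda^\delta=\delta\mu^\circ+(1-\delta)\cA_\lambda .$$
Thus $\cA_\lambda^\delta$ is the polytope $\cA_\lambda$ shrunk slightly toward its center $\mu^\circ$. Every $\mu\in\cA_\lambda$ satisfies $\Tr\mu_i=k_i\sum\lambda_p$.

When $\lambda$ is integral, let $V_\lambda$ be the irreducible representation of $\U(N)$ with highest weight $\lambda$ and character $s_\lambda$. Let $m^\lambda_\mu$ be the multiplicity in $V_\lambda$ of the irreducible representation $V^H_\mu$ of $H$. Define
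\begin{equation}\label{eqn:S}
S_\lambda(\mu)=\inf_{u\in\tot}\Big[\log s_\lambda\big(e^{\sigma(u)}\big)-\langle u,\mu\rangle\Big].
\end{equation}
The function in brackets is convex. Our standing hypotheses, for a fixed $0<\delta<1$, are
\begin{equation}\label{eqn:hyp}
\min_i n_i\ge\delta n,\qquad \lambda_1-\lambda_N\le N/\delta,\qquad \sum_{p=1}^N|\lambda_p-\bar\lambda|\ge\delta N^2 .
\end{equation}

\begin{thm}\label{thm:main}
For all $\delta,\varepsilon>0$ there is $n_0$ with the following property. If $n\ge n_0$, if $\lambda\in\Z^N$ satisfies (\ref{eqn:hyp}), and if $\mu\in\cA^\delta_\lambda$ is dominant and integral, then $m^\lambda_\mu>0$ and
$$S_\lambda(\mu)-\varepsilon N^2\ \le\ \log m^\lambda_\mu\ \le\ S_\lambda(\mu).$$
If $\mu\notin\cA_\lambda$, then $m^\lambda_\mu=0$.
\end{thm}

\begin{thm}\label{thm:support}
For every $\delta>0$ there is $n_0$ such that, if $n\ge n_0$ and $\lambda\in\R^N$ satisfies (\ref{eqn:hyp}), then
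$$\{\mu\in\cA_\lambda^\delta \mid \mu\text{ dominant}\}\ \subset\ \psi(\phi(\cO_\lambda))\ \subset\ \cA_\lambda .$$
\end{thm}

\begin{remark}
The conclusion of Theorem \ref{thm:support} is invariant under rescaling $\lambda$, so it applies to density matrices. The polytope $\cA_\lambda$ is defined by the majorization inequalities $\langle u,\mu\rangle\le\sum_p\sigma(u)^\downarrow_p\lambda_p$, where the arrow denotes non-increasing rearrangement. These are the members of Klyachko's list that correspond to identity permutations. By the theorem, all of his other inequalities together remove only a thin layer.

Some lower bound on the spread of $\lambda$ is necessary. For $V=\C^n\otimes\C^n$ and $\lambda=(N,0,\dots,0)$, the polytope $\cA_\lambda$ is a product of two simplices, but the two marginals always have the same spectrum.
\end{remark}

\subsection{Distinguishable particles, bosons and fermions}
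For $V=\C^a\otimes\C^b$ the multiplicities are Kronecker coefficients, and Theorem \ref{thm:main} is (\ref{eqn:intro}). For $V=\mathrm{Sym}^k\C^n$ or $\wedge^k\C^n$, the multiplicity $m^\lambda_\mu$ is the coefficient of $s_\mu$ in the plethysm $s_\lambda[h_k]$ or $s_\lambda[e_k]$. At $\mu=\mu^\circ$ the infimum in (\ref{eqn:S}) is attained at $u=0$, which gives a product formula.

\begin{cor}
Let $\lambda$ be a partition of $m$ with at most $N$ parts, and assume (\ref{eqn:hyp}). Suppose that one of the following holds:
\begin{enumerate}
\item $N=ab$, both $a$ and $b$ divide $m$, and $G=g\big(\lambda,((m/a)^a),((m/b)^b)\big)$;
\item $N=\binom{n+k-1}{k}$, $n$ divides $km$, and $G=\langle s_\lambda[h_k],s_{((km/n)^n)}\rangle$;
\item $N=\binom nk$, $n$ divides $km$, and $G=\langle s_\lambda[e_k],s_{((km/n)^n)}\rangle$.
\end{enumerate}
Then $G>0$ for large $N$, and uniformly in $\lambda$,
$$G=e^{-o(N^2)}\prod_{1\le p<q\le N}\frac{\lambda_p-\lambda_q+q-p}{q-p}.$$
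\end{cor}

\subsection{Elementary estimates}
From here through Section \ref{sec:proofs} we assume (\ref{eqn:hyp}) and take $n$ large. Positive constants $c,C$ depend only on $\delta$, on the $k_i$, and on the parameters $\eta,\theta$ where these appear. Note that $N\asymp n^k\ge n^2$.

Adding a constant to $\lambda$ only translates the problem, so we take $\lambda_N=0$. Except in the proof of Theorem \ref{thm:support}, $\lambda$ is then a partition. Let $K_1,\dots,K_L$ be its column lengths, so that $\lambda=\sum_t(1^{K_t},0^{N-K_t})$. By the triangle inequality, (\ref{eqn:hyp}) gives
\begin{equation}\label{eqn:columns}
L\le N/\delta,\qquad \sum_{t=1}^L\min(K_t,N-K_t)\ge\delta N^2/2 .
\end{equation}
Since $V_\lambda\subset\bigotimes_t\wedge^{K_t}V$, we have $\log\dim V_\lambda\le N^2/\delta$. The entries of any $\mu\in\cA_\lambda$ lie in $[0,CN^2/n]$.

Call two basis vectors of $V$ {\it adjacent} if one is obtained from the other by moving a single particle. Each basis vector has at most $kn$ neighbors. For a matrix unit $E_{ab}$ in the $i$th factor, with $a\ne b$, the nonzero entries of $\sigma(E_{ab})$ have modulus between $1$ and $k$. They occur exactly at the adjacent pairs in which a particle of species $i$ moves from $b$ to $a$, and there are $\asymp N/n$ such pairs.

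Write $\|\cdot\|_2$ for the Frobenius norm. For $X\in\goh_0$ put $\|X\|=\|\sigma(X)\|_2$ and $|X|=\max_i\|X_i\|_\op$. By invariance, $\phi(\sigma(X))=(I_iX_i)_i$ for constants $I_i$, and $I_i\asymp N/n$ by the preceding paragraph. Hence
\begin{equation}\label{eqn:norms}
\|X\|^2=\sum_iI_i\|X_i\|_2^2,\qquad |X|\le C(n/N)^{1/2}\|X\|,\qquad\|\sigma(X)\|_\op\le k|X| .
\end{equation}
For $A\in\goh$ let $\|A\|_*=\sup\{\langle X,A\rangle\mid X\in\goh_0,\ \|X\|\le1\}$. Then $\|\phi(M)\|_*\le\|M\|_2$. For an operator $Y$ on $V$, we write $Y_0$ for its traceless part.

\begin{lem}\label{lem:group}
For $h\in H$ let $d(h)^2=\sum_i\min_{|\omega|=1}\|h_i-\omega\|_2^2$. Then
$$\|\sigma(h)_0\|_\op\le2k\,d(h),\qquad \|\sigma(h)_0\|_2^2\ge c\,(N/n)\,d(h)^2 .$$
\end{lem}

\begin{proof}
The operator $\sigma(h)$ is within $k\,d(h)$ of a scalar in operator norm, which gives the first bound. For the second, take $h$ diagonal and let $x_p$ be the entries of $\sigma(h)$. Summing over adjacent pairs, we find
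$$4kn\|\sigma(h)_0\|_2^2\ge\sum_{p\sim q}|x_p-x_q|^2\ge\frac{cN}n\sum_{i}\sum_{a,b}|h_{i,a}-h_{i,b}|^2\ge cN\,d(h)^2 .\qedhere$$
\end{proof}

Next we record the properties of $S_\lambda$ that we need. For $y\in\cP_\lambda$ put
$$T_\lambda(y)=\inf_{z\in\R^N}\big[\log s_\lambda(e^z)-\langle z,y\rangle\big].$$
This function is concave and takes values in $[0,\log\dim V_\lambda]$. By convex duality \cite[Theorem 16.3]{Rock}, for $\mu\in\cA_\lambda$ we have
\begin{equation}\label{eqn:duality}
S_\lambda(\mu)=\max\{T_\lambda(y)\mid y\in\cP_\lambda,\ \phi(y)=\mu\}.
\end{equation}
In particular $S_\lambda$ is concave on $\cA_\lambda$, with values in $[0,N^2/\delta]$.

Normalized Schur polynomials are Lorentzian \cite{HMMS}. The coefficient bound of Br\"and\'en, Leake and Pak \cite[\S5]{BLP} therefore applies to them (see also \cite{LZ}). It states that for $y\in\cP_\lambda\cap\Z^N$, the coefficient $K_{\lambda,y}$ of $x^y$ in $s_\lambda(x)$ satisfies
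\begin{equation}\label{eqn:kostka}
K_{\lambda,y}\ge e^{T_\lambda(y)}\prod_{p=1}^N\frac1{e\,(y_p+1)} .
\end{equation}

\begin{lem}\label{lem:ball}
If $z\in\R^N$ has sum zero and $\max|z_p|\le\delta N/2$, then $\bar\lambda\one+z\in\cP_\lambda$. If $A\in\tot_0$ and $|A|\le cN^2/n$, then $\mu^\circ+A\in\cA_\lambda$.
\end{lem}

\begin{proof}
The function $j\mapsto\sum_{p\le j}(\lambda_p-\bar\lambda)$ is concave, vanishes at $0$ and $N$, and has maximum at least $\delta N^2/2$. It is therefore at least $\min(j,N-j)\,\delta N/2$, which bounds the sum of any $j$ entries of $z$. This proves the first claim. For the second, take $z=\sigma((A_i/I_i)_i)$.
\end{proof}

\section{A local limit theorem for coherent states}\label{sec:llt}

\subsection{Coherent states}
A {\it coherent state} is a unit vector $v\in V_\lambda$ in the $\U(N)$-orbit of a highest weight line. Inside $\bigotimes_t\wedge^{K_t}V$ it is a product of decomposable tensors. Let $P_t$ be the orthogonal projection onto the subspace of $V$ represented by the $t$th factor. Then $M_v=\sum_tP_t$ belongs to $\cO_\lambda$, and
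$$\langle v,gv\rangle=\prod_t\det(P_tgP_t),\qquad g\in\mathrm{GL}(V),$$
with each determinant taken on the range of $P_t$. The group $\mathrm{GL}(V)$ permutes the lines spanned by coherent states. By Schur's lemma, the invariant probability measure on coherent states satisfies
\begin{equation}\label{eqn:resolution}
\int\|Bv\|^2\,dv=\frac{\Tr B^\dagger B}{\dim V_\lambda},\qquad B\in\mathrm{End}(V_\lambda).
\end{equation}

Define a seminorm on operators by $q_v(Y)^2=\sum_t\|[P_t,Y]\|_2^2$, so that $q_v(Y)\le\sqrt L\,\|Y_0\|_2$. For unitary $g$ we have $|\det(P_tgP_t)|^2\le\exp(-\|(1-P_t)gP_t\|_2^2)$, and so
\begin{equation}\label{eqn:decay}
|\langle v,gv\rangle|\le\exp(-q_v(g)^2/4).
\end{equation}
We say that $v$ is {\it $\eta$-expanding} if $q_v(Y)\ge\eta\sqrt N\,\|Y_0\|_2$ for all $Y\in\sigma(\goh_0)$, and for all $Y=\sigma(h)$ with $d(h)\ge1/N$.

Fix a dominant integral $\mu\in\cA_\lambda$. Let $v_\mu^*\in(V^H_\mu)^*$ be the unit vector dual to a highest weight vector. We consider the vectors $\xi=v\otimes h_0v^*_\mu$ with $h_0\in H$, on which the center $Z$ of $H$ acts trivially.

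The second factor of $\xi$ is also a product of decomposable tensors, one for each column of each $\mu_i$. We extend the list of projections $P_t$ accordingly. For the columns of $\lambda$ put $\sigma_t=\sigma$. For the columns of $\mu_i$, let $\sigma_t$ be the dual of the defining representation of $\U(n_i)$. There are at most $CN^2/n$ columns of the second kind, so (\ref{eqn:norms}) gives
\begin{equation}\label{eqn:total}
\sum_t\|\sigma_t(X)\|_2^2\le CN\|X\|^2,\qquad X\in\goh_0 .
\end{equation}
For $X\in\goh_0$ put
$$F(X)=\log\langle\xi,e^X\xi\rangle=\sum_t\log\det\big(P_te^{\sigma_t(X)}P_t\big),$$
and let $F_j$ be the term of degree $j$ in its Taylor series. The $F_j$ are real, and
$$F_1(X)=\langle X,\phi(M_v)-h_0\mu h_0^\dagger\rangle,\qquad Q(X):=2F_2(X)=\tfrac12\sum_t\|[P_t,\sigma_t(X)]\|_2^2 .$$
If $v$ is $\eta$-expanding, then $Q(X)\asymp N\|X\|^2$.

\begin{lem}\label{lem:taylor}
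For $j\ge2$, the symmetric multilinear form associated to $F_j$ satisfies
$$|F_j(X^1,\dots,X^j)|\le C^jN\,\|X^1\|\,\|X^2\|\,|X^3|\cdots|X^j| .$$
For $|X|\le c$ we have $F(X)=\sum F_j(X)$ and $\langle\xi,e^{iX}\xi\rangle=\exp\sum i^jF_j(X)$. The same statements hold with $v$ in place of $\xi$.
\end{lem}

\begin{proof}
Expand $\Tr\log(1+P_t(e^Y-1)P_t)$ with $Y=\sigma_t(X)$. The term of degree $j$ is a linear combination of traces $\Tr(B_1Y\cdots B_jY)$ with each $B_l\in\{1,P_t\}$. The sum of the moduli of the coefficients is at most the coefficient of $x^j$ in $-\log(2-e^x)$, which is at most $C^j$. After polarizing, bound any two chosen factors in the Frobenius norm and the rest in the operator norm. Then sum over $t$, using the Cauchy--Schwarz inequality and (\ref{eqn:total}). The same coefficient bound gives convergence.
\end{proof}

\subsection{Overlap with the invariants}
Let $\Theta$ be the orthogonal projection onto the $H$-invariants in $V_\lambda\otimes(V^H_\mu)^*$.

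\begin{prop}\label{prop:llt}
If $v$ is $\eta$-expanding and $F_1=0$, then $\|\Theta\xi\|^2\ge\exp(-Cn^2\log n)$.
\end{prop}

Before the proof, we recall two facts about a smooth function $G$ of a standard Gaussian vector. The Poincar\'e inequality says that $\Var G\le\E|\nabla G|^2$. Chatterjee's second-order Poincar\'e inequality \cite[Theorem 2.2]{Cha} bounds the total variation distance between $G$ and a normal variable with the same mean and variance by
\begin{equation}\label{eqn:chatterjee}
2\sqrt5\,\big(\E|\nabla G|^4\big)^{1/4}\big(\E\|\nabla^2G\|_\op^4\big)^{1/4}\big/\Var G .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:llt}]
We have $\|\Theta\xi\|^2=\int_{H/Z}\langle\xi,h\xi\rangle\,dh$. Let
$$\Omega=\{X\in\goh_0\mid Q(X)\le n^{5/2}\}.$$
On $\Omega$, (\ref{eqn:norms}) gives $|X|^2\le Cn\,Q(X)/N^2\le Cn^{-1/2}$. So $X\mapsto e^{iX}$ embeds $\Omega$ in $H/Z$, and Lemma \ref{lem:taylor} applies there.

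We first discard the complement. Any $h\in H$ lies in $Ze^{iX}$ for some $X\in\goh_0$ with $\sum\|X_i\|_2^2\le C\,d(h)^2$, and then $Q(X)\le C(N^2/n)\,d(h)^2$. Thus $h\notin Ze^{i\Omega}$ implies $d(h)^2\ge cn^{7/2}/N^2$. For such $h$, the bound (\ref{eqn:decay}), expansion and Lemma \ref{lem:group} give
\begin{equation}\label{eqn:minor}
|\langle\xi,h\xi\rangle|\le\exp\big(-c(N^2/n)\,d(h)^2\big)\le\exp(-cn^{5/2}).
\end{equation}

On $\Omega$ the Haar probability measure is $\mathcal J(X)\,dX/\mathrm{Vol}(H/Z)$, where volumes come from the pairing $\langle\cdot,\cdot\rangle$ and
$$\mathcal J(X)=\prod_i\prod_{a<b}\bigg(\frac{\sin((x_{i,a}-x_{i,b})/2)}{(x_{i,a}-x_{i,b})/2}\bigg)^2\le1 .$$
Here $x_{i,a}$ are the eigenvalues of $X_i$. Since $\dim\goh_0\le rn^2$, both $\mathrm{Vol}(H/Z)$ and the reciprocal of $\int e^{-Q/2}dX$ are at most $\exp(Cn^2\log n)$. Let $X$ now be the Gaussian vector with density proportional to $e^{-Q/2}$, and put
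$$\Psi(X)=\mathcal J(X)\exp\sum_{j\ge3}i^jF_j(X).$$
By (\ref{eqn:minor}), it suffices to prove that
\begin{equation}\label{eqn:goal}
\mathrm{Re}\,\E\big[\Psi(X)\one_\Omega(X)\big]\ge c .
\end{equation}

The variable $Q(X)$ is chi-squared with at most $rn^2$ degrees of freedom. For a unit vector $\zeta\in\C^{n_i}$, the Gaussian variable $\langle\zeta,X_i\zeta\rangle$ has variance at most $Cn/N^2$. A union bound over a net of the sphere therefore gives
$$\PP(|X|>s)\le C^n\exp(-cN^2s^2/n).$$
Consequently, for a large constant $C'$, the event
$$\Omega'=\{Q(X)\le C'n^2,\ |X|\le C'n/N\}\subset\Omega$$
has probability at least $1-e^{-n}$. All moments of $Q(X)/n^2$ and of $N|X|/n$ are bounded.

Since $i^3F_3$ is purely imaginary, Lemma \ref{lem:taylor} gives $|\Psi|^2\le\exp(Cn^{5/2}|X|^2)$ on $\Omega$. By the tail bound for $|X|$ and the inequality $N\ge cn^2$, this majorant has expectation at most $\exp(C\sqrt n)$. By Cauchy--Schwarz, $\Omega\setminus\Omega'$ contributes $o(1)$ to (\ref{eqn:goal}).

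Put $W=F_4-\frac1{12}\sum_in_i\Tr X_i^2$. On $\Omega'$ the terms with $j\ge5$ sum to $O(n^5/N^3)=O(1/n)$. Expanding $\log\mathcal J$, we obtain
$$\Psi=\exp\big(-iF_3+W+O(1/n)\big)\qquad\text{on }\Omega'.$$
Measure derivatives in the Euclidean norm $Q^{1/2}$, for which $X$ is a standard Gaussian. Lemma \ref{lem:taylor} and (\ref{eqn:norms}) give
\begin{gather*}
|\nabla F_3|\le CQ^{1/2}|X|,\qquad\|\nabla^2F_3\|_\op\le C|X|,\\
|W|\le CQ\,(|X|^2+n^2/N^2),\qquad|\nabla W|\le CQ^{1/2}(|X|^2+n^2/N^2).
\end{gather*}
Hence $W$ is bounded on $\Omega'$, $\E W=O(1)$, $\Var W=O(n^{-2})$ and $\Var F_3=O(1)$. Also $\E F_3=0$, because $F_3$ is odd.

We claim that $\E e^{-iF_3}=\exp(-\frac12\Var F_3)+o(1)$. If $\Var F_3\le n^{-1/2}$, both sides are $1+o(1)$. Otherwise the bound (\ref{eqn:chatterjee}) is $O(n^{-1/2})$, and the claim follows. Altogether,
$$\E[\Psi\one_\Omega]=\exp\big(\E W-\tfrac12\Var F_3\big)+o(1),$$
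which proves (\ref{eqn:goal}).
\end{proof}

We next relax the condition $F_1=0$. Let $\Pi$ be the orthogonal projection of $V_\lambda$ onto the $H$-highest weight vectors of weight $\mu$. Its rank is $m^\lambda_\mu$, and Schur orthogonality gives
$$\|\Pi v\|^2=\dim V^H_\mu\,\|\Theta(v\otimes v_\mu^*)\|^2.$$
Put $\Delta_0=N^2n^{-6/5}$. Below, $\Delta$ denotes a number with
\begin{equation}\label{eqn:Delta}
\Delta_0\le\Delta\le N^2n^{-11/10}.
\end{equation}
Thus $n^2\log n=o(\Delta)$ and $\Delta=o(N^2)$.

\begin{prop}\label{prop:balance}
If $v$ is $\eta$-expanding and $\|\phi(M_v)-\mu\|_*^2=O(N\Delta)$, then $\|\Pi v\|^2\ge e^{-C\Delta}$.
\end{prop}

\begin{proof}
Take $\xi=v\otimes v^*_\mu$. For $|X|\le c$, Lemma \ref{lem:taylor} gives
$$F(X)\ge-C(N\Delta)^{1/2}\|X\|+cN\|X\|^2 .$$
On a ball of radius $C(\Delta/N)^{1/2}$ for the norm $\|\cdot\|$, we have $|X|\le C(n\Delta)^{1/2}/N\le Cn^{-1/20}$. If the radius is large enough, then $F>0=F(0)$ on the boundary of this ball. So $F$ has an interior local minimum $X_0$, and $F(X_0)\ge-C\Delta$.

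Let $\xi'$ be the normalization of $e^{X_0/2}\xi$. For $X\in\goh_0$ and real $s$,
$$\log\langle\xi',e^{sX}\xi'\rangle=F\big(\log(e^{X_0/2}e^{sX}e^{X_0/2})\big)-F(X_0).$$
This has a local minimum at $s=0$, so the linear term $F_1$ of $\xi'$ vanishes. In passing from $\xi$ to $\xi'$, each $P_t$ moves by $O(|X_0|)$ in operator norm. This changes $q_v(Y)$ by $o(\sqrt N)\|Y_0\|_2$, so the first factor of $\xi'$ is $(\eta/2)$-expanding.

Finally, $\Theta e^{X_0/2}=\Theta$. By Proposition \ref{prop:llt},
$$\|\Theta\xi\|^2=e^{F(X_0)}\|\Theta\xi'\|^2\ge e^{-C\Delta}.\qedhere$$
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Proposition \ref{prop:balance} asks for control of the full marginals and for expansion. In this section we obtain both for any coherent state with the correct {\it diagonal} marginals. We then count such states by a weight multiplicity.

\subsection{Two unitary corrections}
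Let $\mathcal G\subset\U(N)$ be the group of signed permutation matrices. Its order is $2^NN!=e^{o(N^2)}$.

\begin{lem}\label{lem:perm}
For each $M\in\cO_\lambda$ there is $\gamma\in\mathcal G$ such that
$$\|\phi(\gamma M\gamma^\dagger)-\phi(\diag M)\|_*^2\le CN\Delta_0.$$
\end{lem}

\begin{proof}
Rescale so that $\|M\|_\op\le1$. The required bound becomes $CNn^{-6/5}$. Cut $[-1,1]$ into intervals of length at most $n^{-3/5}$, and group the indices $p$ into $O(n^{3/5})$ classes according to the interval containing $M_{pp}$. Let $\gamma$ be a uniform signed permutation that preserves each class. It changes the diagonal of $M$ by a vector of squared norm at most $Nn^{-6/5}$, which is acceptable.

Let $M'=M-\diag M$. The diagonal entries of $\phi(\gamma M'\gamma^\dagger)$ vanish. Each off-diagonal entry is a sum over adjacent pairs, whose terms become orthogonal after averaging over the signs. An ordered adjacent pair occurs in only one entry. Therefore
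\begin{equation}\label{eqn:signs}
\E\|\phi(\gamma M'\gamma^\dagger)\|_*^2\le\frac{Cn}N\sum_{p\ne q}|M_{pq}|^2\,\PP(\gamma p\sim\gamma q).
\end{equation}
If the class of $q$ has at least $n^{6/5}$ elements, then conditioning on $\gamma p$ shows that the probability is at most $Cn^{-1/5}$. There are at most $Cn^{9/5}$ other indices $q$, and $\sum_p|M_{pq}|^2\le1$ for every $q$. So (\ref{eqn:signs}) is at most
$$C(n/N)\big(Nn^{-1/5}+n^{9/5}\big)\le Cn^{4/5}\le CNn^{-6/5}.\qedhere$$
\end{proof}

Fix $0<\theta\le\delta/6$. Let $R_0$ be diagonal, with $\lfloor N/2\rfloor$ entries equal to $1$, the same number equal to $-1$, and at most one zero. For a Haar-distributed $\Gamma\in\U(N)$, put
$$R=\Gamma R_0\Gamma^\dagger,\qquad U=e^{i\theta R},\qquad\tau=\frac{|\Tr U|^2-1}{N^2-1}=\cos^2\theta+O(1/N).$$
We will use concentration on the unitary group \cite[Theorem 5.17]{Meckes}: if $G(\Gamma)$ is $\Lambda$-Lipschitz for the Frobenius norm, then
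\begin{equation}\label{eqn:conc}
\PP(|G-\E G|>s)\le2\exp(-cNs^2/\Lambda^2),\qquad\Var G\le C\Lambda^2/N .
\end{equation}

\begin{lem}\label{lem:noise}
There is $\eta=\eta(\theta,\delta)>0$ such that for every coherent state $v$, with probability at least $1/2$, the state $Uv$ is $\eta$-expanding and
$$\|\phi(M_{Uv})-\tau\phi(M_v)-(1-\tau)\mu^\circ\|_*^2\le Cn^2N .$$
\end{lem}

\begin{proof}
The map $M\mapsto\E\,UMU^\dagger$ commutes with conjugation, fixes $\one$, and has trace $|\Tr U|^2$. It therefore acts on traceless matrices as the scalar $\tau$, and $\E\phi(M_{Uv})=\tau\phi(M_v)+(1-\tau)\mu^\circ$. For $\|X\|=1$, the function $\Tr(\sigma(X)UM_vU^\dagger)$ is $CN$-Lipschitz in $\Gamma$, so its variance is at most $CN$. Summing over an orthonormal basis of $\goh_0$ and applying Markov's inequality, we obtain the displayed bound with probability at least $3/4$.

For expansion, first let $Y$ be a traceless Hermitian operator. For a projection $P$ of rank $K$, expanding the squares gives
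\begin{align*}
\Tr(\ad_P^2\ad_Y^2)&=2(N-K)\Tr(PY^2)+2K\Tr((1-P)Y^2)+4(\Tr PY)^2\\
&\ge2\min(K,N-K)\|Y\|_2^2 .
\end{align*}
The matrix $R$ has mean zero. Its covariance on traceless Hermitian matrices is the scalar $\Tr R_0^2/(N^2-1)\ge1/(N+1)$. Together with (\ref{eqn:columns}), this yields
$$\E\,q_v\big(Y+i\theta[Y,R]\big)^2\ge\theta^2\,\E\,q_v([Y,R])^2\ge\tfrac12\theta^2\delta N\|Y\|_2^2 .$$
Now $q_{Uv}(Y)=q_v(U^\dagger YU)$, and $U^\dagger YU$ differs from $Y+i\theta[Y,R]$ by at most $2\theta^2\|Y\|_2$ in the Frobenius norm. Since $\theta\le\delta/6$ and $L\le N/\delta$, it follows that
$$\big(\E\,q_{Uv}(Y)^2\big)^{1/2}\ge\tfrac12\theta\sqrt{\delta N/2}\,\|Y\|_2 .$$
The function $q_{Uv}(Y)$ is $C\sqrt N\|Y\|_\op$-Lipschitz in $\Gamma$. By (\ref{eqn:conc}), for a suitable $\eta>0$,
\begin{equation}\label{eqn:oneY}
\PP\big(q_{Uv}(Y)<2\eta\sqrt N\|Y\|_2\big)\le2\exp\big(-cN\|Y\|_2^2/\|Y\|_\op^2\big).
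\end{equation}
If $Y=Y_1+iY_2$ with $Y_1,Y_2$ Hermitian, then $q_{Uv}(Y)^2=q_{Uv}(Y_1)^2+q_{Uv}(Y_2)^2$. After changing the constants, (\ref{eqn:oneY}) thus holds for all traceless $Y$.

For $Y\in\sigma(\goh_0)$ and for $Y=\sigma(h)_0$, we have $\|Y\|_2^2\ge c(N/n)\|Y\|_\op^2$, by (\ref{eqn:norms}) and Lemma \ref{lem:group}. For these $Y$, the right side of (\ref{eqn:oneY}) is at most $2\exp(-cn^3)$. The unit sphere of $\sigma(\goh_0)$ and the set $\{\sigma(h)_0\mid d(h)\ge1/N\}$ have $N^{-2}$-nets of size $\exp(Cn^2\log n)$, and all their elements have norm at least $c/N$. A union bound and the inequality $q_{Uv}(Y)\le\sqrt L\|Y\|_2$ show that $Uv$ is $\eta$-expanding with probability $1-o(1)$.
\end{proof}

For $\mu\in\cA^\delta_\lambda$, we compensate in advance for the contraction by $\tau$ by setting
$$\mu^+=\mu^\circ+(\mu-\mu^\circ)/\tau .$$
The point $\mu'=\mu^\circ+(\mu-\mu^\circ)/(1-\delta)$ lies in $\cA_\lambda$, and $\mu^+=(1-s)\mu+s\mu'$ with $0\le s\le2\theta^2/\delta$. Hence
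\begin{equation}\label{eqn:muplus}
\mu^+\in\cA_\lambda,\qquad S_\lambda(\mu^+)\ge S_\lambda(\mu)-2\theta^2N^2/\delta^2 .
\end{equation}
Applying Lemma \ref{lem:perm}, Lemma \ref{lem:noise} and Proposition \ref{prop:balance} in turn gives the following.

\begin{cor}\label{cor:overlap}
There is $C_1=C_1(\theta,\delta)$ with the following property. Let $\Delta$ satisfy (\ref{eqn:Delta}), and let $v$ be a coherent state with $\|\phi(\diag M_v)-\mu^+\|_*^2\le4N\Delta$. Then for some $\gamma\in\mathcal G$,
$$\PP\big(\|\Pi U\gamma v\|^2\ge e^{-C_1\Delta}\big)\ge1/2 .$$
\end{cor}

\subsection{The multiplicities}
For a weight $\omega\in\tot$ of the diagonal torus of $H$, let $\Pi_\omega$ be the projection onto its weight space in $V_\lambda$. There are at most $\exp(Cn\log n)$ such weights, and all of them lie in $\cA_\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $m^\lambda_\mu\le\Tr\Pi_\mu\le e^{-\langle u,\mu\rangle}s_\lambda(e^{\sigma(u)})$ for every $u$. This proves the upper bound and the statement on vanishing. For the lower bound, we fix $\theta$ as above and a small $\beta>0$, and proceed in four steps.

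\smallskip
{\it Step 1: a large weight space.} Choose $y$ attaining the maximum in (\ref{eqn:duality}) for $\mu^+$, and put $s=2/(\delta N)$. Round the entries of $(1-s)y+s\bar\lambda\one$ up or down to obtain $y'\in\Z^N$ with the same sum. By Lemma \ref{lem:ball}, $y'\in(1-s)y+s\cP_\lambda$. By concavity, $T_\lambda(y')\ge S_\lambda(\mu^+)-CN$.

Put $w=\phi(y')$. The entries of $y'-y$ are bounded, so $\|w-\mu^+\|_*^2\le CN\le N\Delta_0$. By (\ref{eqn:kostka}) and (\ref{eqn:muplus}),
\begin{equation}\label{eqn:weight}
\log\Tr\Pi_w\ge\log K_{\lambda,y'}\ge S_\lambda(\mu)-2\theta^2N^2/\delta^2-CN\log N .
\end{equation}

\smallskip
{\it Step 2: scaling by the torus.} Let $v$ be any coherent state such that
\begin{equation}\label{eqn:typical}
\|\Pi_wv\|^2\ge1/(2\dim V_\lambda).
\end{equation}
For $u\in\tot_0$, put $f(u)=\log\langle v,e^{\sigma(u)}v\rangle-\langle u,w\rangle$. Then $f(0)=0$ and
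\begin{equation}\label{eqn:flower}
f(u)\ge\log\|\Pi_wv\|^2\ge-2N^2/\delta .
\end{equation}
Let $j_0=\lceil4/(\delta\beta)\rceil$. For $0\le j\le j_0$, put $\Delta_j=2^j\Delta_0$ and $\kappa_j=\Delta_j/(4\beta N)$. For large $n$, every $\Delta_j$ satisfies (\ref{eqn:Delta}).

Let $u_j$ minimize $f(u)+\kappa_j\|u\|^2$, and let $b_j\in[-2N^2/\delta,0]$ be the minimum value. Since $b_j-b_{j-1}\ge\kappa_j\|u_j\|^2/2$, there is $j\ge1$ with $\kappa_j\|u_j\|^2\le\beta N^2$. Fix such a $j$ and drop it from the notation.

Let $v'$ be the normalization of $e^{\sigma(u)/2}v$. It is a coherent state, and
\begin{equation}\label{eqn:tilt}
\Pi_\omega v'=e^{(\langle u,\omega-w\rangle-f(u))/2}\,\Pi_\omega v .
\end{equation}
The differential of $f$ at $u$ is given by pairing with $\phi(\diag M_{v'})-w$. Thus the first-order condition at $u$ yields
$$\|\phi(\diag M_{v'})-w\|_*^2=4\kappa^2\|u\|^2\le N\Delta,\qquad\langle u,\phi(\diag M_{v'})-w\rangle\le0 .$$
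In particular, Corollary \ref{cor:overlap} applies to $v'$. Let $\gamma$ be the element that it provides.

\smallskip
{\it Step 3: undoing the scaling.} Put $t=\Delta/(2\beta N^2)$. Then $N\|tu\|^2\le\Delta$, and so $|tu|=o(1)$. By Lemma \ref{lem:taylor} for $v'$, and the sign of the linear term found in Step 2,
$$\sum_\omega e^{t\langle u,\omega-w\rangle}\|\Pi_\omega v'\|^2\le e^{C\Delta}.$$
Call $\omega$ {\it good} if $\langle u,\omega-w\rangle\le C_2\beta N^2$. By Markov's inequality, the other weights carry total mass at most $e^{C\Delta-C_2\Delta/2}$. We choose $C_2=C_2(\theta,\delta)$, independently of $\beta$, so that this is at most $\frac14e^{-C_1\Delta}$.

On the event in Corollary \ref{cor:overlap}, the triangle inequality now gives
$$\sum_{\omega\text{ good}}\|\Pi U\gamma\Pi_\omega v'\|\ge\tfrac12e^{-C_1\Delta/2}.$$
Apply Cauchy--Schwarz, substitute (\ref{eqn:tilt}), and use (\ref{eqn:flower}). Taking the expectation over $U$ and summing over all of $\mathcal G$, we find
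\begin{equation}\label{eqn:pointwise}
\sum_{\gamma\in\mathcal G}\sum_\omega\E\,\|\Pi U\gamma\Pi_\omega v\|^2\ge e^{-C_2\beta N^2-o(N^2)}\,\|\Pi_wv\|^2 .
\end{equation}
This holds uniformly over all $v$ satisfying (\ref{eqn:typical}).

\smallskip
{\it Step 4: integration.} Since $\sum_\omega\Pi_\omega=1$ and $U\gamma$ is unitary, (\ref{eqn:resolution}) shows that the integral of the left side of (\ref{eqn:pointwise}) over all coherent states is exactly $|\mathcal G|\,m^\lambda_\mu/\dim V_\lambda$. The integral of $\|\Pi_wv\|^2$ over the set (\ref{eqn:typical}) is at least $(\Tr\Pi_w-\frac12)/\dim V_\lambda$. Hence $m_\mu^\lambda>0$, and by (\ref{eqn:weight}),
$$\log m^\lambda_\mu\ge S_\lambda(\mu)-\big(2\theta^2/\delta^2+C_2(\theta,\delta)\beta+o(1)\big)N^2 .$$
Choosing first $\theta$, then $\beta$, and then $n_0$ completes the proof.
\end{proof}

\subsection{The compatible spectra}

\begin{proof}[Proof of Theorem \ref{thm:support}]
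Given $M\in\cO_\lambda$, conjugate by $H$ so that $\phi(M)$ is diagonal and dominant. Then $\phi(M)=\phi(\diag M)$, which lies in $\cA_\lambda$ by Schur's theorem. This proves the second inclusion.

For the first, write each $M\in\cO_\lambda$ as $\sum_K(\lambda_K-\lambda_{K+1})P_K$, where the $P_K$ project onto the members of a complete flag. Do the same for each $\mu_i$. Define $F$ and $q$ by the same formulae as before, with sums over columns replaced by sums over these projections with their nonnegative real weights. The bounds (\ref{eqn:columns}) and (\ref{eqn:total}) hold in weighted form. Lemmas \ref{lem:taylor}, \ref{lem:perm} and \ref{lem:noise} use only these bounds, as does the construction of $X_0$ in Proposition \ref{prop:balance}. None of them uses integrality.

Let $\mu\in\cA_\lambda^\delta$ be dominant, and take $\theta=\delta/6$. By the Schur--Horn theorem there is $M\in\cO_\lambda$ with $\phi(\diag M)=\mu^+$. Conjugate it by $\gamma$ and by a suitable value of $U$, and then move all the flags by $e^{X_0/2}$. The new flags have $F_1=0$. They define $M'\in\cO_\lambda$ and $h_0\in H$ such that $\phi(M')-h_0\mu h_0^\dagger$ is orthogonal to $\goh_0$. The traces also agree, so $\psi(\phi(M'))=\mu$.
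\end{proof}

\section{Large deviations and the large-rank limit}\label{sec:ldp}

We now let $n\to\infty$ along a sequence with $n_i\ge\delta n$ and $0\le\lambda_p\le N/\delta$. We assume that the empirical measure of the numbers $\lambda_p/N$ converges to a measure $\varrho$ that is not a point mass. Then (\ref{eqn:hyp}) holds for large $n$, after decreasing $\delta$. The empirical measure of the numbers $(\lambda_p-p+\frac{N+1}2)/N$ also converges, and we call its limit $\tilde\varrho$.

The {\it profile} of a dominant $\mu\in\cA_\lambda$ is the tuple of functions
$$f_i(x)=\frac{n_i}{k_iN^2}\,\mu_{i,\lceil n_ix\rceil},\qquad 0<x\le1 .$$
It lies in the space $\mathcal F$ of $r$-tuples of non-increasing functions with values in $[0,1/\delta]$. We give $\mathcal F$ the $L^1$ topology. This topology is compact, and it corresponds to weak convergence of the rescaled empirical spectral measures.

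Let $\cU_R$ be the space of $r$-tuples of functions that are constant on each interval $(\frac{l-1}R,\frac lR]$, and put $\cU=\bigcup_R\cU_R$. For $u\in\cU$, write $(u,f)=\sum_ik_i\int u_if_i$. Let $\nu_u$ be the law of $\sum_i\sum_{j\le k_i}u_i(x_{ij})$, where the $x_{ij}$ are independent and uniform on $(0,1]$.

We recall the theorem of Guionnet and Zeitouni \cite{GZ}. If $A_N,B_N$ are Hermitian matrices of uniformly bounded norm whose spectral measures converge to $\alpha$ and $\alpha'$, then the limit
$$\mathcal I(\alpha,\alpha')=\lim_{N\to\infty}\frac1{N^2}\log\int_{\U(N)}e^{N\Tr(A_N\Gamma B_N\Gamma^\dagger)}\,d\Gamma$$
exists and depends only on $\alpha$ and $\alpha'$. Define
\begin{align*}
\Phi^{\mathrm{cl}}(u)&=\mathcal I(\varrho,\nu_u),\\
\Phi^{\mathrm{qu}}(u)&=\mathcal I(\tilde\varrho,\nu_u)-\frac12\iint\log\frac{2\sinh((x-y)/2)}{x-y}\,\nu_u(dx)\,\nu_u(dy).
\end{align*}
In each case put $I(f)=\sup_{u\in\cU}[(u,f)-\Phi(u)]$. The resulting functions $I^{\mathrm{cl}}$ and $I^{\mathrm{qu}}$ are convex, nonnegative and lower semicontinuous. For integral $\lambda$, we consider as in \cite{CM} the probability measure
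$$\Xi_\lambda(\mu)=m^\lambda_\mu\dim V^H_\mu/\dim V_\lambda .$$

\begin{thm}\label{thm:ldp}
Under these assumptions, the following hold.
\begin{enumerate}
\item For $M$ uniform on $\cO_\lambda$, the profile of $\psi(\phi(M))$ satisfies a large-deviations principle on $\mathcal F$ with speed $N^2$ and rate function $I^{\mathrm{cl}}$.
\item For integral $\lambda$, the profile of a sample from $\Xi_\lambda$ satisfies a large-deviations principle on $\mathcal F$ with speed $N^2$ and rate function $I^{\mathrm{qu}}$.
\item Let $\lambda$ be integral, and let $\mu\in\cA^\delta_\lambda$ be dominant and integral. If the profiles of $\mu$ converge uniformly to a continuous $f$, then
$$\lim_{n\to\infty}\frac{\log m^\lambda_\mu}{N^2}=\frac34+\frac12\iint\log|x-y|\,\tilde\varrho(dx)\,\tilde\varrho(dy)-I^{\mathrm{qu}}(f).$$
\end{enumerate}
\end{thm}

\begin{proof}
For $u\in\tot$, define $\Phi_n(u)$ in the classical and quantum cases respectively by
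$$e^{N^2\Phi_n(u)}=\E\,e^{\Tr(\sigma(u)M)},\qquad e^{N^2\Phi_n(u)}=s_\lambda(e^{\sigma(u)})/\dim V_\lambda .$$
These functions are convex and invariant under permuting the entries of each $u_i$. We regard $u\in\cU$ as the element of $\tot$ with entries $u_i(a/n_i)$. Then the spectral measure of $\sigma(u)$ tends to $\nu_u$. Also $\langle u,\mu\rangle=N^2((u,f)+o(1))$, uniformly over $\mu$, where $f$ is the profile of $\mu$.

The Weyl character formula and the Harish-Chandra--Itzykson--Zuber formula give
$$\frac{s_\lambda(e^z)}{\dim V_\lambda}=\prod_{p<q}\frac{z_p-z_q}{2\sinh((z_p-z_q)/2)}\int_{\U(N)}e^{\Tr(z\Gamma\ell\Gamma^\dagger)}\,d\Gamma,\qquad\ell_p=\lambda_p-p+\tfrac{N+1}2 .$$
So in both cases $\Phi_n(u)\to\Phi(u)$ for $u\in\cU$. Since $\mathcal F$ is compact, parts (1) and (2) reduce to upper and lower bounds for small balls.

\smallskip
{\it Upper bounds.} In the classical case, $\langle u,\psi(\phi(M))\rangle\le\max_{h\in H}\Tr(\sigma(huh^\dagger)M)$. Up to an additive error of $1$, we may restrict $h$ to a net of size $\exp(Cn^2\log n)$. By the invariance of $M$, the exponential moment of the left side is at most $e^{N^2\Phi_n(u)+o(N^2)}$.

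In the quantum case, $\Xi_\lambda(\mu)e^{\langle u,\mu\rangle}\le\dim V^H_\mu\,e^{N^2\Phi_n(u)}$. Both $\dim V^H_\mu$ and the number of possible $\mu$ are $e^{o(N^2)}$. In either case, Markov's inequality gives the upper bound.

\smallskip
{\it Choice of tilt.} Suppose that $I(f)<\infty$. Fix $R$, and let $f^R\in\cU_R$ be obtained by averaging $f$ over each interval. For $\kappa>0$, let $u_n$ maximize $(u,f)-\Phi_n(u)-\kappa(u,u)$ over $\cU_R$. Pointwise convergence of convex functions is locally uniform, so $u_n$ converges to the corresponding maximizer $u_*$ for $\Phi$. Comparison with $u=0$ gives $\kappa(u_*,u_*)\le I(f)$. Hence $\kappa u_*\to0$ as $\kappa\to0$.

Put $a_n=N^2\nabla\Phi_n(u_n)\in\cA_\lambda$, with the gradient taken in $\tot$. By symmetry, its entries are constant over each interval. By the first-order condition, after the normalization used for profiles, these constants converge to the values of $f^R-2\kappa u_*$. Moreover,
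\begin{equation}\label{eqn:recovery}
\lim_{n\to\infty}\big[N^{-2}\langle u_n,a_n\rangle-\Phi_n(u_n)\big]=(u_*,f)-2\kappa(u_*,u_*)-\Phi(u_*)\le I(f).
\end{equation}
Taking $R$ large and then $\kappa$ small, we can place the profile of $\psi(a_n)$ in any given neighborhood of $f$ for all large $n$.

\smallskip
{\it The lower bound in (1).} Tilt the law of $M$ by $e^{\Tr(\sigma(u_n)M)}$. Before tilting, $y=\diag M$ is a linear image of a uniform point of a Gelfand--Tsetlin polytope \cite{Bary}, so its law is log-concave. Repeated eigenvalues are covered by taking a limit. The tilted law of $y$ is therefore log-concave as well, and its mean $\bar y$ satisfies $\phi(\bar y)=a_n$.

Let $p$ be a log-concave probability density on $\R^d$ with mean $0$ and support $D$. For $0<\zeta<1$,
$$\int_{\zeta D}p\ \ge\ \zeta^dp(0)^{1-\zeta}\int p^\zeta\ \ge\ \zeta^d,$$
because Jensen's inequality gives $\log p(0)\ge\int p\log p$ and $\log\int p^\zeta\ge(\zeta-1)\int p\log p$. Thus $\max_p|y_p-\bar y_p|\le\zeta N/\delta$ with tilted probability at least $\zeta^N$.

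Conditionally on this event, the law of $M$ is invariant under conjugation by diagonal sign matrices. The computation in (\ref{eqn:signs}) shows that $\|\phi(M-y)\|_*^2\le CnN^2$ with conditional probability at least $1/2$. By the Hoffman--Wielandt inequality, the profile of $\psi(\phi(M))$ is then within $O(\zeta+\sqrt{n/N})$ of that of $\psi(a_n)$. On the same event,
$$\Tr(\sigma(u_n)M)\le\langle u_n,a_n\rangle+C\zeta|u_n|N^2.$$
Removing the tilt, using (\ref{eqn:recovery}), and letting $\zeta\to0$ gives the lower bound.

\smallskip
{\it The lower bound in (2).} The infimum defining $S_\lambda(a_n)$ is attained at $u_n$. So (\ref{eqn:recovery}) gives
\begin{equation}\label{eqn:San}
S_\lambda(\psi(a_n))=S_\lambda(a_n)\ge\log\dim V_\lambda-N^2(I(f)+o(1)).
\end{equation}
Round the entries of $(1-2\zeta)\psi(a_n)+2\zeta\mu^\circ$ to integers, preserving the traces, and sort them. The result $\mu$ is dominant and integral, and each entry has moved by at most $1$. By Lemma \ref{lem:ball},
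$$\mu\in(1-2\zeta)\psi(a_n)+\zeta\mu^\circ+\zeta\cA_\lambda\subset\cA_\lambda^\zeta,$$
and by concavity $S_\lambda(\mu)\ge(1-2\zeta)S_\lambda(a_n)$. Theorem \ref{thm:main} now gives
$$N^{-2}\log\Xi_\lambda(\mu)\ge-I(f)-C\zeta-o(1).$$
Letting $\zeta\to0$ proves (2).

\smallskip
{\it Proof of (3).} By Weyl's dimension formula, $N^{-2}\log\dim V_\lambda$ tends to the sum of the first two terms in the statement. The logarithmic singularity is harmless because the points $\ell_p/N$ are $1/N$-separated. By Theorem \ref{thm:main}, it remains to show that
$$N^{-2}\big(S_\lambda(\mu)-\log\dim V_\lambda\big)\to-I(f).$$
The upper bound follows from (\ref{eqn:S}). Since $S_\lambda(\mu)\ge0$, it also shows that $I(f)<\infty$.

For the lower bound, fix $0<s<1$. Since the convergence is uniform and $f$ is continuous, we can choose $R$ and $\kappa$ so that $|\mu-a_n|\le cs\delta N^2/n$ for large $n$. By Lemma \ref{lem:ball} and the assumption $\mu\in\cA^\delta_\lambda$, the point $\mu'=\mu+\frac{1-s}s(\mu-a_n)$ lies in $\cA_\lambda$. As $\mu=(1-s)a_n+s\mu'$, we have $S_\lambda(\mu)\ge(1-s)S_\lambda(a_n)$. Now use (\ref{eqn:San}) and let $s\to0$.
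\end{proof}

\section{Directions for further research}\label{sec:further}

We close by describing the limits of the results above.

\subsection{Random matrix theory}
We have assumed that the dimensions $n_i$ are comparable and that the number of particles is fixed. For $\C^a\otimes\C^b$ with $a\gg b$, the cubic phase in Proposition \ref{prop:llt} need not have bounded variance, and a finer expansion would be needed. It would also be interesting to find the true size of the error in Theorem \ref{thm:main}, and to describe positivity inside the layer $\cA_\lambda\setminus\cA^\delta_\lambda$.

\subsection{Quantum information theory}
Hypothesis (\ref{eqn:hyp}) excludes states of rank $o(N)$. For pure bipartite states the majorization inequalities are far from sufficient. We leave open the question of the smallest rank at which the conclusion of Theorem \ref{thm:support} begins to hold, and the form of the rate function below that rank.

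\begin{thebibliography}{99}

\bibitem{AK} M. Altunbulak and A. Klyachko, \emph{The Pauli principle revisited}, Comm. Math. Phys. \textbf{282} (2008).

\bibitem{BH} A. Barvinok and J. A. Hartigan, \emph{An asymptotic formula for the number of non-negative integer matrices with prescribed row and column sums}, Trans. Amer. Math. Soc. \textbf{364} (2012).

\bibitem{Bary} Yu. Baryshnikov, \emph{GUEs and queues}, Probab. Theory Related Fields \textbf{119} (2001).

\bibitem{BGH} S. Belinschi, A. Guionnet and J. Huang, \emph{Large deviation principles via spherical integrals}, arXiv:2004.07117.

\bibitem{BLP} P. Br\"and\'en, J. Leake and I. Pak, \emph{Lower bounds for contingency tables via Lorentzian polynomials}, Israel J. Math. \textbf{253} (2023); arXiv:2008.05907.

\bibitem{Cha} S. Chatterjee, \emph{Fluctuations of eigenvalues and second order Poincar\'e inequalities}, Probab. Theory Related Fields \textbf{143} (2009).

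\bibitem{CDKW} M. Christandl, B. Doran, S. Kousidis and M. Walter, \emph{Eigenvalue distributions of reduced density matrices}, Comm. Math. Phys. \textbf{332} (2014).

\bibitem{CM} B. Collins and C. McSwiggen, \emph{Projections of orbital measures and quantum marginal problems}, arXiv:2112.13908.

\bibitem{FW} C. Franks and M. Walter, \emph{Minimal length in an orbit closure as a semiclassical limit}, arXiv:2004.14872.

\bibitem{GZ} A. Guionnet and O. Zeitouni, \emph{Large deviations asymptotics for spherical integrals}, J. Funct. Anal. \textbf{188} (2002); addendum, \textbf{216} (2004).

\bibitem{Heck} G. J. Heckman, \emph{Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups}, Invent. Math. \textbf{67} (1982).

\bibitem{HMMS} J. Huh, J. Matherne, K. M\'esz\'aros and A. St.~Dizier, \emph{Logarithmic concavity of Schur and related polynomials}, Trans. Amer. Math. Soc. \textbf{375} (2022).

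\bibitem{IMW} C. Ikenmeyer, K. Mulmuley and M. Walter, \emph{On vanishing of Kronecker coefficients}, Comput. Complexity \textbf{26} (2017).

\bibitem{IP} C. Ikenmeyer and G. Panova, \emph{Rectangular Kronecker coefficients and plethysms in geometric complexity theory}, Adv. Math. \textbf{319} (2017).

\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{Kly} A. Klyachko, \emph{Quantum marginal problem and representations of the symmetric group}, arXiv:quant-ph/0409113.

\bibitem{KLLR} T. C. Kwok, L. C. Lau, Y. T. Lee and A. Ramachandran, \emph{The Paulsen problem, continuous operator scaling, and smoothed analysis}, Proc. STOC 2018.

\bibitem{KLR} T. C. Kwok, L. C. Lau and A. Ramachandran, \emph{Spectral analysis of matrix scaling and operator scaling}, SIAM J. Comput. \textbf{50} (2021).

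\bibitem{LZ} J. Leake and Z. Zhang, \emph{Bounding and approximating Kostka numbers}, arXiv:2611.14322.

\bibitem{MM} S. Matsumoto and C. McSwiggen, \emph{Moments of random quantum marginals via Weingarten calculus}, Int. Math. Res. Not. (2023).

\bibitem{Meckes} E. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{NS} H. Narayanan and S. Sheffield, \emph{Large deviations for random hives and the spectrum of the sum of two random matrices}, arXiv:2111.00421.

\bibitem{PP} I. Pak and G. Panova, \emph{Bounds on Kronecker coefficients via contingency tables}, Linear Algebra Appl. \textbf{602} (2020).

\bibitem{Reuvers} R. Reuvers, \emph{Generalized Pauli constraints in large systems: the Pauli principle dominates}, J. Math. Phys. \textbf{62} (2021).

\bibitem{Rock} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

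\bibitem{Slonim} Z. Slonim, \emph{Kronecker coefficients of large degree and Littlewood--Richardson inequalities}, arXiv:2611.11593.

\bibitem{Zhang} L. Zhang, \emph{Marginal spectral distributions on regular bipartite unitary orbits}, arXiv:2608.30370.

\end{thebibliography}

\end{document}
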